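\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Naked singularities with smooth data]{On the existence of naked singularities with smooth data for self-gravitating scalar fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^\infty$ asymptotically flat Cauchy data on $\RR^3$ which form a naked singularity under the Einstein--scalar field equations
$$\Ric(g)=2\Re\sum_{j=1}^d d\phi_j\otimes d\bar\phi_j,\qquad \Box_g\phi_j=0,$$
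when the number $d$ of fields is large. The earlier examples for massless scalar fields arise from data of finite regularity.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the formation of naked singularities for
$$\Ric(g)=2\Re\sum_{j=1}^d d\phi_j\otimes d\bar\phi_j,\qquad \Box_g\phi_j=0,\leqno(P)$$
where $g$ is a Lorentzian metric in $3+1$ dimensions and $\phi_1,\dots,\phi_d$ are complex functions. The matter equations are linear, so any singularity is produced by gravity.

We use the terminology of \cite[Definition 1.1]{rsr}. Take an asymptotically flat outgoing null hypersurface with geodesic generator $L$, and the ingoing null geodesics which leave it with velocity $\underline L$, where $g(L,\underline L)=-2$. Future null infinity is incomplete if their affine lengths stay bounded along a sequence of starting points going to infinity. A maximal globally hyperbolic development of complete data with this property is said to contain a naked singularity.

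The first examples for a real scalar field are due to Christodoulou \cite{c94}, who also proved that they are unstable under rough perturbations \cite{c99}. In these examples the gradient of the field is only H\"older continuous across the past light cone of the singular point, so the data already carry a mild singularity. Limited regularity is also a feature of the generalizations by Singh \cite{singh}, of the stability theory of Singh and Zheng \cite{sz,z1}, of the charged examples of Zheng \cite{z2}, and of the vacuum examples of Rodnianski and Shlapentokh-Rothman \cite{rsr,sr}. Examples with smooth data are known for dust \cite{c84} and for perfect fluids \cite{ghj}, which are models that become singular even without gravity.

For scalar fields, naked singularities with smooth data were found numerically by Choptuik \cite{chop} and, in the complex case, by Hirschmann and Eardley \cite{he}. Reiterer and Trubowitz \cite{rt} gave a computer assisted construction of Choptuik's solution, but only near the causal past of the singular point. Cicortas and Kehle \cite{ck} constructed smooth exterior regions with an incomplete null infinity. They left open the existence of a smooth interior, and with it the formation of a naked singularity from smooth data.

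We answer this last question when the field has enough components.

\begin{theorem}\label{main}
For every sufficiently large $d$ there are $C^\infty$ Cauchy data for $(P)$ on $\RR^3$, which outside a ball are those of a time symmetric Schwarzschild slice with $\phi_j=0$, and whose maximal future development has the following properties.
\begin{enumerate}
\item[(i)] Future null infinity is incomplete.
\item[(ii)] The scalar curvature tends to infinity along a timelike curve of finite length.
\item[(iii)] The metric is spherically symmetric and no sphere of symmetry is trapped. From every point there starts a future complete null geodesic on which the area radius tends to infinity.
\end{enumerate}
\end{theorem}

To obtain these data we look for self-similar solutions. Let $\ell\ge1$, $\la=\sqrt{\ell(\ell+1)}$, and let $Y_1,\dots,Y_{2\ell+1}$ be orthogonal real spherical harmonics of degree $\ell$ and equal norm, with $\sum Y_j^2=1$. We take $\phi_j=\phi Y_j$, any further fields being zero, and
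\begin{equation}\label{ansatz}
g=e^{-2\ep t}\bigl(N(\rho)^2(-dt^2+d\rho^2)+R(\rho)^2g_{S^2}\bigr),\qquad \phi=e^{-it}F(\rho),\qquad \ep>0.
\end{equation}
The singular point is at $t=\infty$, and its past light cone is at $\rho=\infty$. With $h=R'/R$, $\nu=N'/N$ and $n=N^2/R^2$, we are led to the initial value problem
\begin{equation}\label{ivp}
\begin{gathered}
F''+2hF'+(1-2i\ep-\la^2n)F=0,\\
\nu'+2h\nu=2|F|^2,\qquad h'+2h^2=2\ep^2+n(1-\la^2|F|^2),\\
N\to1,\quad R/\rho\to1,\quad F/F_0\to\alpha>0\quad\mbox{as }\rho\to0.
\end{gathered}
\end{equation}
Here $F_0$ is the multiple of the spherical Bessel function $j_\ell$ with $F_0(\la)=\la^{-2/3}$.

\begin{theorem}\label{ss}
There is $c>0$ with the following property. Given an integer $k\ge0$, for all large $\ell$ there exist $\alpha>0$ and $0<\ep\le e^{-c\la}$ such that the solution of \eqref{ivp} is global, and \eqref{ansatz} extends across the cone $\rho=\infty$ as a $C^\infty$ self-similar solution of $(P)$. The extension has no trapped spheres, and the area radius tends to infinity on every outgoing cone from the center. Moreover, $\Re F$ has exactly $k$ zeros in $(0,21\la/20]$, and $|F|\le e^{-c\la}$ beyond this interval.
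\end{theorem}

\begin{remark}
These solutions are slowly evaporating geons: thin shells of radiation, held together by their own gravity, which leak through a potential barrier and shrink. This picture, and the limit equations \eqref{lim} below in an equivalent form, go back to Wheeler \cite{w}. See also Brill and Hartle \cite{bh}, and \cite{aft} for rigorous static shells of massless particles. The combination of scaling and phase rotation in \eqref{ansatz} comes from \cite{he}, and the use of a full multiplet of harmonics from \cite{ovcu,alc}.
\end{remark}

As far as we know, these are the first naked singularities with smooth data for massless scalar fields in $3+1$ dimensions. We do not treat a single field, and we make no claim of stability.

The proof starts from the shooting scheme by which Cort\'azar, Garc\'{\i}a-Huidobro and Yarur \cite{cghy} found sign changing bound states of $\Delta_mu+f(u)=0$; see also \cite{mtw}. Initial values are sorted by the number of zeros of the solution. This number is unbounded at one end of the range and vanishes at the other, and it can change only by passing through a decaying solution. In our problem the field cannot decay forever. Smoothness at the cone requires it to emerge from the barrier as a purely outgoing wave, and this is one complex condition. Its real part is met by counting zeros as $\alpha$ varies. Its imaginary part is met by choosing $\ep$ so that the shrinking balances the leak.

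Section \ref{prel} studies \eqref{ivp} up to the outer edge of the shell. In Section \ref{exist} we solve the matching problem and prove Theorem \ref{ss}. Theorem \ref{main} is deduced in Section \ref{flat}, and Section \ref{final} contains some comments.

\section{Some properties of the solutions with a regular center}\label{prel}

For $g=-\Omega^2du\,dv+r^2g_{S^2}$ and $\phi_j=\phi(u,v)Y_j$, the identity $\sum dY_j\otimes dY_j=\frac{\la^2}2g_{S^2}$ reduces $(P)$ to
\begin{gather}
(\Omega^{-2}r_u)_u=-r\Omega^{-2}|\phi_u|^2,\qquad(\Omega^{-2}r_v)_v=-r\Omega^{-2}|\phi_v|^2,\label{ray}\\
\begin{gathered}
(rr_u)_v=-\tfrac14\Omega^2(1-\la^2|\phi|^2),\qquad(\log\Omega)_{uv}+r_{uv}/r=-\Re(\phi_u\bar\phi_v),\\
r\phi_{uv}+r_u\phi_v+r_v\phi_u=-\la^2\Omega^2\phi/(4r).
\end{gathered}\label{wave}
\end{gather}

\begin{proposition}\label{basic}
Problem \eqref{ivp} has a local solution, depending continuously on $(\alpha,\ep)$, for which \eqref{ansatz} solves $(P)$ and is smooth at the center. It satisfies
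\begin{equation}\label{flux}
\Im(\bar FF')=\ep\nu.
\end{equation}
\end{proposition}

\begin{proof}
Expand $\log N$, $R^2/\rho^2$ and $F/\rho^\ell$ in powers of $\rho^2$. The equations determine their $j$-th coefficients in this order, after division by $2j(2j+1)$, $(2j+1)(2j+2)$ and $2j(2j+2\ell+1)$. The singular point is of Fuchsian type, so the series converge, locally uniformly in the parameters. Their parity shows that $g$ and $\phi_j$ are smooth at $\rho=0$.

Both $R^2\Im(\bar FF')$ and $\ep R^2\nu$ vanish at $0$ and have derivative $2\ep R^2|F|^2$. This gives \eqref{flux}. The function
$$\mathcal H=h^2+2\nu h-\ep^2-n(1-\la^2|F|^2)-|F'|^2-|F|^2$$
satisfies $\mathcal H'=-4h\mathcal H+4\ep(\ep\nu-\Im(\bar FF'))$. Hence $R^4\mathcal H$ is constant, and so $\mathcal H=0$. In the null coordinates $t\mp\rho$, equations \eqref{ray}--\eqref{wave} are linear combinations of \eqref{ivp}, \eqref{flux} and $\mathcal H=0$.
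\end{proof}

To cross the cone we need outgoing coordinates. Where $h>\ep$, set
\begin{equation}\label{change}
\begin{gathered}
-\ep u=e^{-\ep(t-\rho)},\qquad y=Re^{-\ep\rho},\qquad D=\frac{dy}{d\rho}=y(h-\ep),\\
a=ny^2/D,\qquad b=D+2\ep y,\qquad \Phi=e^{-i\rho}F,\qquad\psi=y\Phi.
\end{gathered}
\end{equation}
We regard $a,b,D,\Phi,\psi$ as functions of $y$, and primes on them denote $d/dy$. Then
\begin{equation}\label{bondi}
g=-ab\,du^2-2a\,du\,dr+r^2g_{S^2},\qquad\phi=(-\ep u)^{i/\ep}\Phi(y),\qquad y=\frac r{-\ep u}.
\end{equation}
For \eqref{bondi}, the $rr$ and angular components of the Einstein equations and the wave equation read
\begin{gather}
a'=ay|\Phi'|^2,\qquad(yb)'=a(1-\la^2|\Phi|^2),\label{ab}\\
D\psi''+(b'+2i)\psi'=B\psi,\qquad D=b-2\ep y,\quad B=\frac{\la^2a}{y^2}+\frac{b'}y.\label{lin}
\end{gather}
The cone is now a zero of $D$. Also $|\nabla r|^2=b/a$, so no sphere is trapped while $a,b>0$.

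\begin{remark}\label{bianchi}
Every smooth continuation of our solution which satisfies \eqref{ab}--\eqref{lin} with $a>0$ solves $(P)$. This is the usual argument of Bondi. The difference between the two sides of the Einstein equations has the form $e_1g^{(2)}+e_2\,du^2$, where $g^{(2)}$ is the $(u,r)$ part of $g$. The contracted Bianchi identity gives $e_1=0$ and $\partial_r(r^2e_2)=0$, and $e_2=0$ near the center.
\end{remark}

For large $\la$ the field concentrates where $\rho-\la=O(\la^{1/3})$. We will see that it is described there by
\begin{equation}\label{lim}
w''=Vw,\qquad V''=6|w|^2,\qquad w/A\to\alpha,\quad V+2x\to0\quad\mbox{as }x\to-\infty,
\end{equation}
where $A(x)=\operatorname{Ai}(-2^{1/3}x)/\operatorname{Ai}(0)$, so that $A''=-2xA$. This is the one dimensional Schr\"odinger--Newton system. Shooting from a center of symmetry was applied to it in \cite{csv}.

\begin{proposition}\label{limbasic}
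For $\alpha>0$, problem \eqref{lim} has a unique maximal solution. It is real and depends continuously on $\alpha$, and $(w/\alpha,V)\to(A,-2x)$ in $C^1_{loc}(\RR)$ as $\alpha\to0$. Moreover
\begin{equation}\label{I}
I:=w'^2-Vw^2=(4-V'^2)/12,
\end{equation}
and $V$ is strictly convex and tends to $+\infty$ at both ends of its domain.
\end{proposition}

\begin{proof}
With $w=Az$, the problem is equivalent near $-\infty$ to
\begin{equation}\label{volt}
z=\alpha+\int_{-\infty}^xA(s)^{-2}\int_{-\infty}^sA^2(V+2t)z\,dt\,ds,\qquad V+2x=6\int_{-\infty}^x\int_{-\infty}^sA^2|z|^2\,dt\,ds.
\end{equation}
Since $A'\ge A>0$ near $-\infty$, the integral operator in $z$ has size and Lipschitz constant $O(A(x_0)^2)$ on bounded subsets of $L^\infty(-\infty,x_0)$. The contraction principle gives the first assertions. Identity \eqref{I} follows from $I'=-V'w^2=-V'V''/6$.

Suppose that $V'\le0$ everywhere. Then $-2<V'\le0$, the solution is global, and $\int w^2<\infty$. If $V\ge0$ everywhere, then $w$ is positive and increasing, which is impossible. Thus for large $x$ we have $c\le-V\le Cx$ and, by \eqref{I}, $c\le I\le1/3$, with positive constants $c,C$. In particular $w$ and $w'$ are bounded. Integration of
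$$(ww'/V)'=I/V+2w^2-ww'V'/V^2$$
gives $\int^\infty I/|V|<\infty$, a contradiction. So $V'$ is eventually positive. As $w$ solves a linear equation, the solution can be continued while $V$ is bounded. Therefore $V\to+\infty$.
\end{proof}

From now on $\La$ is a large absolute constant, to be fixed in Section \ref{exist}.

\begin{lemma}\label{shoot}
Given $k\ge0$, there exist $0<\alpha_-<\alpha_+$ and a continuous function $\xi=\xi(\alpha)$ on $[\alpha_-,\alpha_+]$ such that $w$ has exactly $k$ zeros in $(-\infty,\xi)$, and
$$V(\xi)=\La^2,\qquad V'(\xi)=2+O(\La^{-6}),\qquad0<|w(\xi)|\le3\La^{-4}.$$
The quotient $w'(\xi)/w(\xi)$ equals $-3\La$ for $\alpha=\alpha_-$ and $0$ for $\alpha=\alpha_+$.
\end{lemma}

\begin{proof}
The minimum of $V$ is continuous in $\alpha$, and negative for small $\alpha$. By \eqref{volt} we have $V>-2x$ and $w\ge\alpha A$ for $x\le0$. Hence for large $\alpha$ the minimum is attained at some $x<0$, and is positive. Let $\alpha_1$ be the first value for which $\min V=0$. For $\alpha\le\alpha_1$ let $\xi(\alpha)$ be the unique point where $V=\La^2$ and $V'>0$.

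Define a continuous angle by $\cot\vartheta=w'/(\La w)$, with $\vartheta\in(0,\pi/2)$ near $-\infty$. It crosses a multiple of $\pi$, always upwards, exactly at the zeros of $w$. The function $\Theta(\alpha)=\vartheta(\xi(\alpha))$ is continuous. We split $(0,\alpha_1]$ into
$$\mathcal P_k=\{\Theta<k\pi+\pi/2\},\qquad\mathcal N_k=\{\Theta>(k+1)\pi-\arctan(1/3)\}$$
and the remaining set $\mathcal G_k$. The first two sets are relatively open. We have $\alpha_1\in\mathcal P_k$, because $V\ge0$ forces $w,w'>0$. All small $\alpha$ lie in $\mathcal N_k$, because $A$ has infinitely many zeros and $\xi(\alpha)\to\infty$ as $\alpha\to0$. Consequently $\mathcal G_k$ contains an interval $[\alpha_-,\alpha_+]$ with $\Theta(\alpha_-)=(k+1)\pi-\arctan(1/3)$ and $\Theta(\alpha_+)=k\pi+\pi/2$. On this interval $w$ has $k$ zeros before $\xi$, and $-3\La\le w'(\xi)/w(\xi)\le0$.

It remains to estimate $\eta=|w(\xi)|$. Let $x_*$ be the last zero of $V$. On $[x_*,\xi]$ we have $(ww')'\ge0$, so $ww'\le0$ and $|w|\ge\eta$. By \eqref{I}, $|w'(x_*)|\le1/\sqrt3$ and $V'^2\le4+12\La^2w^2$. Thus
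$$\frac1{\sqrt3}\ge\int_{x_*}^\xi V|w|\,dx=\int_0^{\La^2}\frac{V|w|}{V'}\,dV\ge\frac{\La^4\eta}{2\sqrt{4+12\La^2\eta^2}}.$$
For $\La\ge2$ this gives $\eta\le3\La^{-4}$. Then $|I(\xi)|\le81\La^{-6}$, and \eqref{I} gives the value of $V'(\xi)$.
\end{proof}

\begin{lemma}\label{conv}
Let $\rho_1=\la+\la^{1/3}\xi(\alpha)$. If $\la$ is large, $\alpha\in[\alpha_-,\alpha_+]$ and $0<\ep\le\la^{-10}$, then the solution of \eqref{ivp} exists on $(0,\rho_1]$. On this interval $h>\ep$, and $\Re F$ has exactly $k$ zeros. As $\la\to\infty$, uniformly in $\alpha$ and $\ep$,
$$\bigl(\la^{2/3}F,\ \la F',\ \la^{2/3}(\la^2n-1),\ \la h,\ \la\nu\bigr)(\rho_1)\to\Bigl(w,\ w',\ V,\ \frac{4-V'}6,\ \frac{2+V'}3\Bigr)(\xi).$$
\end{lemma}

\begin{proof}
In this proof constants may depend on $\alpha_\pm$. Put $\gamma=\la^{2/3}$, $x=(\rho-\la)/\la^{1/3}$, $f_0=\rho F_0$ and $A_\la=\gamma F_0$. Then $f_0''=(\la^2/\rho^2-1)f_0$. The function $\zeta=\rho f_0'/f_0$ satisfies $\zeta(0)=\ell+1$ and $\rho\zeta'=\zeta-\zeta^2+\la^2-\rho^2$, so $\zeta>\sqrt{\la^2-\rho^2}$ on $(0,\la)$. In particular $\la^{-1/3}f_0$ takes values in $(0,1]$ for $x\le0$, and equals $1$ at $x=0$. Passing to the limit in its equation, we find that $A_\la\to A$ in $C^1_{loc}$, as functions of $x$. For $x\le-1$ we have $\zeta\ge\gamma$. Hence each integration from $0$ of $A_\la^2$ times a fixed power of $\rho$ gains a factor $C\rho/\gamma$.

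Let $x\le-1$, and suppose that $|F|\le4\alpha F_0$ and $\frac12\le N,R/\rho\le2$ up to the point considered. We integrate $(R^2\nu)'=2R^2|F|^2$ and $(R^2)''=4\ep^2R^2+2N^2(1-\la^2|F|^2)$. Since $\gamma^3=\la^2$, we obtain successively
\begin{gather*}
\la\nu=O(A_\la^2),\qquad N=1+O(A_\la^2/\gamma),\qquad(R^2)''=2+O(\ep^2\rho^2+\gamma A_\la^2),\\
R^2/\rho^2=1+O(\ep^2\rho^2+A_\la^2/\gamma),\qquad\rho h=1+O(\ep^2\rho^2+A_\la^2).
\end{gather*}
Now $(RF)''=(\la^2n+R''/R-1+2i\ep)RF$, and this coefficient differs from $\la^2/\rho^2-1$ by $O(\ep+\gamma^2A_\la^2/\rho^2)$. So $z=RF/f_0$ satisfies $(f_0^2z')'=f_0^2\,O(\ep+\gamma^2A_\la^2/\rho^2)$, whence
$$z'=O(\ep\rho+\gamma A_\la^2/\rho),\qquad z=\alpha+O(\ep\rho^2+A_\la^2).$$
Fix $x_0\le-1$ with $A(x_0)$ small. For $x\le x_0$ and large $\la$ these estimates improve the assumed bounds, and so they hold throughout that range. They also give $\Re F>0$ and $h>\ep$ there.

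As functions of $x$, the quantities $w_\la=\gamma F$, $V_\la=\gamma(\la^2n-1)$, $H=\la h$ and $K=\la\nu$ solve
\begin{gather*}
w_\la''+2Hw_\la'/\gamma=(V_\la+2i\ep\gamma)w_\la,\qquad V_\la'=2(1+V_\la/\gamma)(K-H),\\
K'=2|w_\la|^2-2HK/\gamma,\qquad H'=2\ep^2\gamma^2-2H^2/\gamma+(1+V_\la/\gamma)(1/\gamma-|w_\la|^2).
\end{gather*}
Take any sequence of parameters with $\la\to\infty$. Along a subsequence, $\alpha$ and the data at $x_0$ converge. The limit solves
$$w''=Vw,\qquad V'=2(K-H),\qquad K'=2|w|^2,\qquad H'=-|w|^2,$$
and by our estimates $w/A-\alpha$, $V+2x$, $H-1$ and $K$ are all $O(A^2)$ for $x\le x_0$. It is therefore the solution of \eqref{lim}, with $H=(4-V')/6$ and $K=(2+V')/3$. The convergence extends up to $\xi$ by continuous dependence. The lemma follows, since the zeros of $w$ are simple, $w(\xi)\ne0$, and $V'<3$ on $(-\infty,\xi]$.
\end{proof}

\section{Existence of self-similar solutions, proof of Theorem \ref{ss}}\label{exist}

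In this section $c$, $C$ and the implied constants are positive and absolute. We choose first $\La$ large, and then $\la$ large depending on $\La$ and $k$. The parameters range over
$$\alpha\in[\alpha_-,\alpha_+],\qquad\ep\in[\ep_-,\ep_+],\qquad\ep_-=e^{-\la^4},\quad\ep_+=\la^{-10}.$$

Multiplying $R$ and $N$ by the same constant does not change $h$, $\nu$ or $n$. We use this freedom to have $y=\la$ at $\rho=\rho_1$. Set
$$G=b/a,\qquad U=\la^2ab/y^2,\qquad p=(F'/F+h)(\rho_1).$$
By Lemma \ref{conv}, at $y=\la$ we have
\begin{equation}\label{data}
G=\tfrac19+O(\La^{-1}),\qquad U=1+\la^{-2/3}(\La^2+o(1)),\qquad0<|\Phi|\le4\La^{-4}\la^{-2/3}.
\end{equation}
By \eqref{flux}, $\Im p=\ep\nu/|F|^2$. Therefore
\begin{equation}\label{p}
\la^{1/3}\Re p=w'(\xi)/w(\xi)+o(1),\qquad\ep\le\Im p\le\la\ep.
\end{equation}

For $y\ge\la$ we first solve \eqref{lin} on a trial metric. Let
$$\omega(y)=\exp\bigl(-(y-\la)/\la^{1/3}\bigr)+\la^{-20}y^{-3}.$$
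Let $\mathcal X$ be the set of pairs $(\sigma,\tau)$ of real continuous functions on $[\la,4/\ep_-]$, with $\sigma$ Lipschitz, such that
\begin{equation}\label{X}
|\sigma|\le\La^{-1}\la^{-7/3}y\,\omega,\qquad|\sigma'|\le\omega,\qquad|\tau|\le\La^{-1}\la^{-1}\omega.
\end{equation}
This set is convex and closed in the uniform norm. Given $(\sigma,\tau)\in\mathcal X$, we continue $a$ and $b$ from their values at $y=\la$ by
\begin{equation}\label{trial}
\frac{a'}a=\tau+\frac{\la^2a\sigma}{yb},\qquad(yb)'=a(1-\la^2\sigma).
\end{equation}
The term with $\sigma$ in the first equation makes $\sigma$ cancel in $(ab)'$, which is needed to control the barrier near the shell.

\begin{lemma}\label{outer}
Let $a,b$ be given by \eqref{trial}. Then \eqref{lin} has a unique solution on $[\la,4/\ep]$ such that $\psi'$ is Lipschitz and $\psi(\la)=\la e^{-i\rho_1}F(\rho_1)$. With $\Phi=\psi/y$ and $P=i+\ep+(D\psi'/\psi)(\la)$, the following hold.
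\begin{enumerate}
\item[(i)] $-5\La/2\le\la^{1/3}\Re P\le-\La/2$.
\item[(ii)] $\Im P\le e^{-c\la}$. If $\ep=\ep_-$, then $\Im P\ge e^{-C\la^3}$.
\item[(iii)] $y|\Phi|+y^2|\Phi'|\le e^{-c\la}$ for $y\ge4\la/3$.
\item[(iv)] Let $\chi$ be a fixed smooth cutoff, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Then
$$(\tilde\sigma,\tilde\tau):=\chi(\ep y)\Bigl(|\Phi|^2,\ y|\Phi'|^2-\frac{\la^2a|\Phi|^2}{yb}\Bigr)\in\mathcal X.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=y/\la$ and $Q=DB-1+\ep^2$.
\medskip

\noindent{\bf Claim 1.} We have $a=3+O(\La^{-1})$ and $G=1-\frac8{9s}+O(\frac1{\La s})$. On $[\la,2\la]$,
\begin{equation}\label{Q}
(\La^2-1)\la^{-2/3}+(s-1)/5\le Q\le(\La^2+1)\la^{-2/3}+7(s-1).
\end{equation}
On $[2\la,\la^3]$ the function $Q$ is decreasing, and it vanishes at a point $y_0\in(2\la,3\la)$.

Indeed, \eqref{trial} is equivalent to
$$(yG)'+\tau yG=1-2\la^2\sigma,\qquad(\log U)'=\tau+(1/G-3)/y.$$
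By \eqref{X}, $\int\la^2|\sigma|\le C\la/\La$ and $\int y|\tau|\le C\la^{1/3}$. Together with \eqref{data}, the first equation gives the estimate for $G$. The second then gives
$$\partial_s\log U=\partial_s\log U_0+O(\La^{-1}s^{-2}),\qquad U_0=(9s-8)/s^3.$$
Hence $U=U_0(1+O(\La^{-1}))$, and $a=s\sqrt{U/G}=3+O(\La^{-1})$. For $1\le s\le2$ we have $(s-1)/4\le U_0-1\le6(s-1)$. There $b'=(a-b-\la^2a\sigma)/y=O(\la^{-1/3})$, so
$$DB-U=-2\ep yU/b+Db'/y=O(\la^{-4/3}).$$
This proves \eqref{Q}. For $y\ge2\la$ we have $\omega\le2\la^{-20}y^{-3}$, and therefore
\begin{equation}\label{coef}
|b'|+y|b''|\le C\la y^{-2},\qquad|B|+y|B'|\le C\la^2y^{-2}.
\end{equation}
On $[2\la,\la^3]$ we have $U'\le-c\la^2y^{-3}$, which dominates $(DB-U)'=O(\ep\la^2y^{-2}+\la y^{-4})$. Since $U_0(3)<1<U_0(2)$, the claim follows.
\medskip

In particular $1/4\le D\le4$ on $[\la,\la^3]$. The function $D$ has a single zero $y_c$, with $5/4\le\ep y_c\le7/4$, and $|D|$ is comparable to $\ep|y-y_c|$.
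\medskip

\noindent{\bf Claim 2.} The solutions of \eqref{lin} with Lipschitz derivative are the multiples of a single one, $\psi_0$. On $[\la^3,4/\ep]$ it satisfies $\psi_0=1+O(\la^{-1})$ and $|\psi_0'|+|\psi_0''|\le C\la^2y^{-2}$.

Put $\beta=b'+2i$, $q=B/\beta$ and $Z=\psi'-q\psi$. Equation \eqref{lin} says that $D\psi''=-\beta Z$, that is,
$$Z'+(\beta/D+q)Z=-(q'+q^2)\psi.$$
We work on $[\la^3,4/\ep]$, where $\int|q|\le C/\la$ and $|q'+q^2|\le C\la^2y^{-3}$. The real part of $\beta/D$ is $b'/D$. By \eqref{coef} it has bounded integral over $y\le1/\ep$, and it is $O(\la\ep/|y-y_c|)$ for $y\ge1/\ep$. Hence, for $t$ between $y_c$ and $y$, the kernel $\mathcal K(y,t)=\exp(-\int_t^y(\beta/D+q))$ satisfies
$$|\mathcal K(y,t)|\le C\bigl(|y-y_c|/|t-y_c|\bigr)^{1/2}.$$
Now $\psi'$ is Lipschitz exactly when $Z=O(|y-y_c|)$. By the bound on $\mathcal K$, this holds exactly when
$$Z(y)=-\int_{y_c}^y\mathcal K(y,t)(q'+q^2)\psi\,dt,$$
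and then $|Z|\le C\la^2y^{-2}\ep|y-y_c|\sup|\psi|$. The equation $\psi=\psi(y_c)+\int_{y_c}^y(q\psi+Z)$ is thus a contraction with constant $C/\la$. We take $\psi_0(y_c)=1$. On $[\la,\la^3]$ the equation is regular, so the claim is proved.
\medskip

On $[\la,\la^3]$ we use the variable $\rho$ given by $d\rho=dy/D$ and $\rho=\rho_1$ at $y=\la$, although we continue to name points by their value of $y$. Let $f$ be a multiple of $\psi_0e^{(i+\ep)\rho}$ with $|f|=1$ at $y=\la^3$. There $f_\rho/f=i+o(1)$. With $J=\Im(\bar ff_\rho)$ we have
\begin{equation}\label{f}
f_{\rho\rho}=(Q+2i\ep)f,\qquad J_\rho=2\ep|f|^2,\qquad(|f_\rho|^2-Q|f|^2)_\rho=4\ep J-Q_\rho|f|^2.
\end{equation}

\noindent{\bf Claim 3.} There is $y_*\in[3\la/2,y_0]$ such that $|f|$ is positive and nonincreasing on $[\la,y_*]$, while $|f|\le C\la^3$ and $1/2\le J\le2$ on $[y_*,\la^3]$. Moreover $|f|\ge c$ at $y=4\la/3$.

We move inwards from $\la^3$. As long as $y\ge y_0$ and $J\ge1/2$, the last identity in \eqref{f} and Claim 1 give $|f_\rho|^2\le3$. Hence $|f|\le C\la^3$, and $J=1+o(1)+O(\ep\la^9)$. So these bounds hold on all of $[y_0,\la^3]$. The bounds for $|f|$ and $J$ persist further inwards while $(|f|^2)_\rho>0$.

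This inequality cannot hold on all of $[3\la/2,y_0]$. If it did, then on $[3\la/2,2\la]$, where $Q\ge1/10$ and $|f||f_\rho|\ge1/2$, we would have
$$(|f|^2)_{\rho\rho}=2|f_\rho|^2+2Q|f|^2\ge c(1+|f|^2).$$
Then $1+|f|^2$ would grow by a factor $e^{c\la}$, contradicting $|f|\le C\la^3$. Let $y_*$ be the largest point of $[3\la/2,y_0]$ where $(|f|^2)_\rho\le0$. As $|f|^2$ is convex in $\rho$ where $Q\ge0$, it is nonincreasing on $[\la,y_*]$. Finally $Q$ is bounded, so $|f_\rho|$ at $y_*$ is at most $C\sup|f|$, taken over the preceding $\rho$-interval of length one. Since $|f||f_\rho|\ge1/2$ at $y_*$, the last assertion follows.
\medskip

Thus $\psi_0(\la)\ne0$, so that $\psi$ exists and is unique, and $P=f_\rho/f$ at $y=\la$. Set $X=(\rho-\rho_1)/\la^{1/3}$.
\medskip

\noindent{\bf Claim 4.} On $[\la,4\la/3]$,
\begin{equation}\label{decay}
-\frac{|f|_\rho}{|f|}\ge\max\Bigl\{\frac\La{2\la^{1/3}},\frac{\sqrt{s-1}}4\Bigr\},\qquad\la^{1/3}|f_\rho|\le\Bigl(2\La+\frac{C(1+X)}\La\Bigr)|f|.
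\end{equation}

By \eqref{f}, $|f|_{\rho\rho}\ge Q|f|$. So $\zeta=-|f|_\rho/|f|$ satisfies $\zeta\ge0$ and $\zeta_\rho\le\zeta^2-Q$ on $[\la,3\la/2]$. Let $\kappa^2$ be the lower bound in \eqref{Q} at the point considered. Comparison backwards from $3\la/2$ gives $\zeta\ge\kappa\tanh(\kappa\la/24)\ge3\kappa/4$, which implies the first inequality. For the second, we apply Taylor's formula on $[X,X+2/\La]$, where $|f|$ is nonincreasing. It gives
$$|f_X|\le\bigl(\La+\La^{-1}\la^{2/3}\sup|Q+2i\ep|\bigr)|f|,$$
and we use \eqref{Q}.
\medskip

\noindent{\bf Conclusion.} Statement (i) is \eqref{decay} at $X=0$. By \eqref{decay} and Claim 3, $|f|$ drops by a factor $e^{c\la}$ between $\la$ and $4\la/3$, and in particular $|f|\ge e^{c\la}$ at $y=\la$. Since $\Im P=J/|f|^2$ and $J\le2$, the first part of (ii) follows. Gronwall's inequality gives $|f|\le e^{C\la^3}$ on $[\la,\la^3]$. If $\ep=\ep_-$, then \eqref{f} yields $J\ge1/2$ at $y=\la$, and this proves the second part.

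On $[4\la/3,\la^3]$, Claim 3 bounds $|f|$, and hence $|f_\rho|$, by $C\la^3$ times the value of $|f|$ at $4\la/3$. This is exponentially small compared with the value at $\la$. Together with Claim 2 we get (iii). In turn, (iii) gives \eqref{X} for $(\tilde\sigma,\tilde\tau)$ when $y\ge4\la/3$.

On $[\la,4\la/3]$ write again $F=e^{i\rho}\Phi$, a multiple of $fe^{-\ep\rho}/y$. By \eqref{f} and Claim 3, $|J|\le C+C\ep\la|f|^2$. Using also \eqref{data} and \eqref{decay}, we find
\begin{gather*}
|F|^2\le16\La^{-8}\la^{-4/3}e^{-\La X},\qquad|F_\rho|\le C\La\la^{-1/3}(1+X)|F|,\\
|\Im(\bar FF_\rho)|\le C\ep\la|F|^2+e^{-c\la}.
\end{gather*}
Moreover
$$\tilde\tau=yD^{-2}\Bigl(|F_\rho|^2-2\Im(\bar FF_\rho)+(1-UD^2/b^2)|F|^2\Bigr),$$
where $1-UD^2/b^2=O(\La^2\la^{-2/3}(1+X))$ by Claim 1. Since $(1+X)^2e^{-\La X}\le C\omega$, we conclude that
$$\tilde\sigma\le C\La^{-8}\la^{-4/3}\omega,\qquad|\tilde\sigma'|\le\omega,\qquad|\tilde\tau|\le C\La^{-6}\la^{-1}\omega.$$
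This proves (iv) for large $\La$.
\end{proof}

The constant $\La$ is now fixed.

\begin{lemma}\label{match}
There exist $\alpha\in[\alpha_-,\alpha_+]$ and $\ep\in[\ep_-,e^{-c\la}]$ such that the solution of Lemma \ref{conv} continues to a $C^\infty$ solution of \eqref{ab}--\eqref{lin} on $0<y\le2/\ep$. For $y\ge\la$ it is one of the solutions described in Lemma \ref{outer}.
\end{lemma}

\begin{proof}
On $[\alpha_-,\alpha_+]\times[\ep_-,\ep_+]\times\mathcal X$ consider the map
$$(\alpha,\ep,\sigma,\tau)\mapsto\bigl(\Pi_1(\alpha-\Re(p-P)),\ \Pi_2(\ep-\Im(p-P)),\ \tilde\sigma,\ \tilde\tau\bigr),$$
where $\Pi_1,\Pi_2$ are the nearest point projections onto the two intervals. For fixed $\la$ the functions $\psi''$ are uniformly bounded, so the image is relatively compact. If the arguments converge, then $a$ and $b$ converge in $C^1$, and every $C^1$ limit of the functions $\psi$ solves the limiting equation and has a Lipschitz derivative. By uniqueness, the map is continuous. Schauder's theorem provides a fixed point.

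By \eqref{p}, Lemma \ref{shoot} and Lemma \ref{outer}(i), $\Re(p-P)$ is negative when $\alpha=\alpha_-$ and positive when $\alpha=\alpha_+$. By \eqref{p} and Lemma \ref{outer}(ii), $\Im(p-P)$ is negative when $\ep=\ep_-$ and positive when $\ep=\ep_+$. So at the fixed point neither parameter is an endpoint, and $p=P$. This means that $\psi'$ is continuous at $y=\la$, and it gives $\ep\le\Im P\le e^{-c\la}$. Since $(\sigma,\tau)=(\tilde\sigma,\tilde\tau)$, equations \eqref{trial} reduce to \eqref{ab} for $y\le2/\ep$.

The system is regular, and so the solution is smooth, except possibly at $y_c$. Suppose that $\psi^{(j)}$ is Lipschitz near $y_c$, as we know for $j=1$. By \eqref{ab}, the $j$-th derivatives of $\beta=b'+2i$ and $B$ are Lipschitz. Differentiating \eqref{lin} $j$ times for $y\ne y_c$, we obtain
$$D\psi^{(j+2)}+\beta_j\psi^{(j+1)}=g_j,\qquad\beta_j=\beta+jD',$$
with $g_j$ Lipschitz. The function $Z_j=\psi^{(j+1)}-g_j/\beta_j$ is bounded, and $Z_j'+\beta_jZ_j/D$ is bounded. Near $y_c$ we have $b'=o(\ep)$, hence $(y-y_c)\Re(\beta_j/D)\ge1/2$. Integrating from $y_c$ with the integrating factor, we find that $Z_j/(y-y_c)$ is bounded. Therefore $Z_j'$ is bounded and $\psi^{(j+1)}$ is Lipschitz across $y_c$. Smoothness follows by induction.
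\end{proof}

\begin{lemma}\label{beyond}
The solution of Lemma \ref{match} extends to all $y>0$. For $\theta:=\ep y\ge2$,
\begin{equation}\label{far}
y|\Phi'|+|\Phi|/\ep\le e^{-c\la},\qquad b/a=1+O(\la^{-2}),\qquad2<b\le\tfrac{16}5(\theta/2)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
At $\theta=2$ we have $|a-3|\le1/10$ and $G=1+O(\la\ep)$. Suppose that $y|\Phi'|+\la|\Phi|\le1/\la$ on an interval starting there. By \eqref{ab},
\begin{equation}\label{G}
(yG)'=1-\la^2|\Phi|^2-y^2|\Phi'|^2G,
\end{equation}
and $0\le ya'/a\le\la^{-2}$. This gives the last two statements in \eqref{far} on the interval. It follows that
$$2\theta/5\le-D\le2\theta,\qquad|b'|\le C\theta^{1/2}/y,\qquad|B|\le C\la^2\theta^{1/2}/y^2.$$

Let $\Xi=D\psi'+2(i+\ep)\psi$ and $\mathcal M=|\Xi|/\theta+|\psi'|$, so that $|\psi|\le\theta\mathcal M$. By \eqref{lin},
$$\Xi'=B\psi,\qquad|\psi'|'\le\bigl(|b'||\psi'|+|B||\psi|\bigr)/|D|.$$
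As $\la^2\ep\le1$, we obtain $d\mathcal M/d\theta\le C\theta^{-3/2}\mathcal M$. Thus $\mathcal M\le Ce^{-c\la}$ by Lemma \ref{outer}(iii). Since $|\Phi|\le\ep\mathcal M$ and $y\Phi'=\psi'-\Phi$, we get the first statement in \eqref{far}. It improves our assumption, and the lemma follows by continuation.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ss}}]
By Lemmas \ref{match} and \ref{beyond} and Remark \ref{bianchi}, formula \eqref{bondi} defines a smooth solution of $(P)$ for all $u<0$ and $r\ge0$, with $a,b>0$. For $y<y_c$ the change of variables \eqref{change} can be reversed, and $\rho\to\infty$ as $y\to y_c$.

By Lemma \ref{conv}, $\Re F$ has $k$ zeros in $(0,\rho_1]$, and $\arg F(\rho_1)$ is within $o(1)$ of a multiple of $\pi$. The point $\rho=21\la/20$ corresponds to some $y\in[101\la/100,5\la/4]$. On $[\la,5\la/4]$ we have $|f|\ge e^{c\la}$ by \eqref{decay} and Claim 3, so
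$$|(\arg F)_\rho|=|J|/|f|^2\le C\ep\la+e^{-c\la}.$$
Hence $\Re F$ has no further zeros there. The bound for $|F|$ follows from \eqref{decay} and Lemma \ref{outer}(iii).
\end{proof}

\section{Asymptotically flat data, proof of Theorem \ref{main}}\label{flat}

We take a solution from Theorem \ref{ss}, with $\ell$ large, and truncate it as in \cite{c94}, but on a spacelike hypersurface. Define the Hawking mass by $1-2m/r=|\nabla r|^2$. In the self-similar solution $m\ge0$, by \eqref{G}.
\medskip

\noindent{\bf The data.} With $-\ep u=e^{-\ep T}$, the two dimensional part of \eqref{bondi} is
$$-ae^{-2\ep T}(D\,dT^2+2\,dT\,dy).$$
A graph $T(y)$ is spacelike if $T'<0$ and $DT'>-2$, and a line $y=\mathrm{const}$ is spacelike if $D<0$. By \eqref{far} there is $\bar y\in(2/\ep,6/\ep)$ with $b(\bar y)=\ep\bar y$. We may therefore choose a smooth, spherically symmetric, spacelike hypersurface $\Sigma\cong\RR^3$ which is a level set of $t$ near the center and eventually follows the line $y=\bar y$. After a translation in $T$, it follows this line for $r\ge1/2$.

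By the choice of $\bar y$, $\nabla r$ is tangent to this part of $\Sigma$. There the induced metric is $(1-2m/r)^{-1}dr^2+r^2g_{S^2}$, and the second fundamental form has only a radial component. Let $\dot\phi$ be the unit normal derivative of $\phi$, and $\phi_r$ its derivative along $\Sigma$. The momentum constraint says that the radial component equals $r\Re(\dot\phi\,\bar\phi_r)$, up to a sign convention. The Hamiltonian constraint is the linear equation
$$2m_r=r^2|\dot\phi|^2+(1-2m/r)r^2|\phi_r|^2+\la^2|\phi|^2.$$
By \eqref{bondi} and \eqref{far}, $r|\dot\phi|+r|\phi_r|+\la|\phi|\le Ce^{-c\la}$ and $m\le C\la^{-2}r$.

We multiply $\phi$ and $\dot\phi$ by $\chi(r)$, and solve the two constraints again for $r\ge2$. The resulting data are smooth and unchanged for $r\le2$. For $r\ge3$ they are time symmetric Schwarzschild data of mass $M\le C\la^{-2}$. We have $0\le m\le M$ for $r\ge1$.
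\medskip

\noindent{\bf The development.} In the self-similar solution, consider the ingoing ray which leaves $\Sigma$ at $r=1$. Along it $dT/dy=-2/D$ and $d\log r/dy=b/(yD)$. By \eqref{far}, $u\to0$ as $y\to\infty$, and $r\ge c_0$ on the whole ray, with $c_0>0$ an absolute constant. We take $\ell$ so large that $M\le c_0/4$.

Label the ingoing rays by $v=r$ on $\Sigma$. We solve \eqref{wave} in
$$\mathcal R=\{v\ge1,\ -v/(\ep\bar y)\le u<0\},$$
with the new data on $\Sigma$ and the self-similar data on $v=1$. This is a semilinear wave system in $1+1$ dimensions, and it propagates \eqref{ray}. Its smooth local solution can be continued as long as $\log r$, $\log\Omega$, $\phi$ and the first derivatives of $r$ and $\phi$ are locally bounded.

By \eqref{ray}, $r_u<0$. Equations \eqref{ray}--\eqref{wave} give
\begin{equation}\label{mass}
2m_v=\Bigl(1-\frac{2m}r\Bigr)\frac{r^2|\phi_v|^2}{r_v}+\la^2|\phi|^2r_v,\qquad\Bigl(\log\frac{\Omega^2}{|r_v|}\Bigr)_v=\frac{r|\phi_v|^2}{r_v},
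\end{equation}
and the same identities with $u$ in place of $v$. As long as $r_v>0$, we thus have $m_u\le0\le m_v$. Hence $0\le m\le M$ and $r\ge c_0$, so that
$$\tfrac12\le1-2m/r=-4\Omega^{-2}r_ur_v\le1.$$
In particular $r_v$ cannot vanish. By \eqref{mass}, the variation of $\log(\Omega^2/r_v)$ along an outgoing ray is at most $4M/c_0\le1$. The same holds for $\log(\Omega^2/|r_u|)$ along an ingoing ray. Consequently, with absolute constants,
\begin{equation}\label{comp}
|r_u(u,v)|\asymp|r_u(u,v')|,\qquad r_v(u,v)\asymp r_v(u',v),\qquad\Omega^2\asymp|r_u|r_v.
\end{equation}
So $\log r$, $r_u$, $r_v$ and $\log\Omega$ are locally bounded in terms of the data. The equation for $\phi$ is linear with locally bounded coefficients, and Gronwall's inequality bounds $\phi$, $\phi_u$ and $\phi_v$. The solution therefore exists in all of $\mathcal R$. By uniqueness it is the self-similar solution for $v\le2$, and the Schwarzschild solution in the domain of dependence of $\Sigma\cap\{r\ge3\}$.

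Let $\mathcal D$ be the union of $\mathcal R$ with the part of the self-similar spacetime which lies above $\Sigma$ and inside the ray $v=1$. It is a smooth future development of the data.

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We first check the three properties in $\mathcal D$. Let $u=u_0$ be the outgoing cone which leaves $\Sigma$ at $r=4$. It lies in the Schwarzschild region. Every outgoing ray enters $\mathcal R$, and by \eqref{comp} both $r$ and the affine parameter $\int\Omega^2dv$ tend to infinity along it. This is (iii).

On $u=u_0$ take $L=\Omega^{-2}\partial_v$. The normalized ingoing geodesics have velocity $4\Omega^2(u_0,v)\Omega^{-2}\partial_u$. By \eqref{comp}, their affine length is
$$\int_{u_0}^0\frac{\Omega^2(u,v)}{4\Omega^2(u_0,v)}\,du\le C\int_{u_0}^0\frac{|r_u(u,4)|}{|r_u(u_0,4)|}\,du\le\frac{4C}{|r_u(u_0,4)|}$$
for all $v\ge4$. This is (i).

In the region \eqref{ansatz} the scalar curvature equals
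$$2e^{2\ep t}N^{-2}\bigl(|F'|^2+(\la^2n-1)|F|^2\bigr).$$
For small fixed $\rho>0$ it tends to infinity as $t\to\infty$. The curve $\Gamma$ on which $\rho$ and the angles are fixed is timelike and has finite length. This is (ii).

It remains to prove that $\mathcal D$ is the whole maximal future development. If it were not, some future directed timelike curve in $\mathcal D$ would converge to a point of that development outside $\mathcal D$. By global hyperbolicity, the past of the curve in $\mathcal D$ would lie in a compact subset of the development. If $u\to0$ along the curve, this past contains the central line, and hence the final part of $\Gamma$, where the curvature is unbounded. Otherwise $v\to\infty$ along the curve, since it leaves every compact subset of $\mathcal D$. Then its past contains the whole end of $\Sigma$. Both cases are impossible.
\end{proof}

\section{Concluding remarks}\label{final}

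By Claim 1 in Lemma \ref{outer}, the ratio $2m/r$ is close to $8/9$ at the outer edge of the shell, which is the classical value for geons. On the past light cone of the singularity it is $O(\la\ep)$, hence exponentially small, while the field oscillates infinitely often with small amplitude. Small oscillating fields with small $2m/r$ are also what appear in the exterior regions of \cite{ck}, where it is observed that a smooth interior would have to contain a region with $2m/r$ of order one. For a field with many components, the shell provides such a region.

The size of $\ell$ is used twice, to make the shell thin and to make the leak small. We have not computed how large it must be. The argument does not cover $\ell=0$, which corresponds to the solution of \cite{he}, nor a single real field. Finally, our data are special, so Theorem \ref{main} does not decide weak cosmic censorship for generic data. It shows that for $(P)$ with large $d$ the genericity assumption cannot be dropped, even for $C^\infty$ data with compactly supported matter.

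\end{document}
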